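\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{DEF}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{Problem}{Problem}
\numberwithin{equation}{section}
\def\nat{{\mathbb N}}
\def\que{{\mathbb Q}}
\def\real{{\mathbb R}}
\def\zed{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\N{{\mathcal N}}
\def\T{{\mathcal T}}
\def\sM{{\mathsf M}}
\def\bu{{\mathbf u}}
\def\ep{\varepsilon}
\def\lam{\lambda}
\def\om{\omega}
\def\tr{\operatorname{tr}}
\def\sgn{\operatorname{sgn}}
\def\Rad{\operatorname{Rad}}
\title[The failure of dimension reduction]{Local embedding properties of non-commutative $L^p$-spaces:\\ the failure of dimension reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
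Every $k$-dimensional subspace of $L^p$ embeds almost isometrically in $\ell^p_m$, with $m$ polynomial in $k$. Naor, Pisier and Schechtman asked whether the trace class has a similar property, for bounded distortion and $m\times m$ matrices. It is proved that no computable bound on $m$ exists, in any Schatten class $C_p$ with $1\le p<\infty$, $p\ne2$, even when the distortion is almost polynomial in $k$.

{\bf Theorem.} {\it Let $f$ be a computable function, and let $\ep$ be a computable function decreasing to zero. For all large $k$ there is a $k$-dimensional subspace of $C_p$ which does not embed in $C_p^{f(k)}$, or in $L^p(C_p^{f(k)})$, with distortion $k^{\ep(k)}$.}

For $p>2$ these subspaces may be taken with unconditional bases, which refutes a dichotomy proposed by Raynaud and Xu. A corresponding theorem is obtained for finite subsets of $C_p$. It is also shown, for rational $p$, that no algorithm estimates within a constant factor the least distortion of a finite-dimensional space in $C_p$. The proofs use the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen.
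\end{abstract}
\maketitle

{\parskip=0pt
\centerline{\sc Contents}
\begin{itemize}
\item[\S1.] Introduction.
\item[\S2.] Near equality in the Clarkson--McCarthy inequalities.
\item[\S3.] The norm inequality associated with a game.
\item[\S4.] Proof of the Main Theorem.
\item[\S5.] An improvement of the Main Theorem for $p>2$.
\item[\S6.] Complements on finite subsets and on decidability.
\item[] References
\end{itemize}}

\section{Introduction}

Let $1\le p<\infty$. We write $C_p$ for the Schatten $p$-class and $C_p^m$ for its $m\times m$ version. By theorems of Schechtman \cite{Sch}, Bourgain, Lindenstrauss and Milman \cite{BLM}, and Talagrand \cite{T}, each $k$-dimensional subspace of $L^p$ embeds almost isometrically in $\ell^p_m$, where $m$ is $k^{\max(1,p/2)}$ up to logarithmic factors. This is a basic tool in the local theory of $L^p$. Naor, Pisier and Schechtman \cite{NPS} asked whether each $k$-dimensional subspace of $C_1$ embeds with bounded distortion in $C_1^m$ for some $m=k^{O(1)}$. We show that the answer is negative, for every $p\neq2$, with any computable function in place of a polynomial.

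The question belongs to the circle of problems studied by Haagerup, Rosenthal and Sukochev \cite{HRS}, who determine how much non-commutativity an algebra $\N$ needs for $L^p(\N)$ to contain a given space. Their Corollary~1.4 strengthens, for $p<2$, McCarthy's theorem \cite{McC} that the spaces $C_p^n$ do not embed uniformly in $L^p$. Our result measures the non-commutativity needed by a space of dimension $k$. So we allow the target to have an arbitrary commutative part.

The {\it distortion\/} of an embedding $J$ is $\|J\|\,\|J^{-1}\|$. For a finite-dimensional normed space $E$, let $d_p(E,m)$ be the infimum of the distortions of all real-linear embeddings of $E$ in Bochner spaces $L^p(\mu;C_p^m)$, with $\mu$ arbitrary. These spaces contain $C_p^m$. More generally, they contain $L^p(\N)$ isometrically whenever all irreducible representations of $\N$ have dimension at most $m$.

Call a pair $(f,\ep)$ {\it admissible\/} if $f:\nat\to\nat$ and $\ep:\nat\to\que$ are computable, and $\ep$ is positive, non-increasing and tends to zero. For instance, $f(k)$ may be a tower of exponentials of height $k$, and $\ep(k)$ may be of the order of $1/\log\log\log k$. We shall often use
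\[
\ep_0(k)=\big\lceil\sqrt{\log_2 2k}\,\big\rceil^{-1},\qquad\text{for which }k^{\ep_0(k)}\to\infty .
\]
The following is the Main Theorem.

\begin{thm}\label{main}
Let $1\le p<\infty$, $p\ne2$, and let $(f,\ep)$ be admissible. For every sufficiently large $k$ there is a $k$-dimensional subspace $E$ of some $C_p^n$ such that
\[
d_p\big(E,f(k)\big)>k^{\ep(k)} .
\]
\end{thm}

The distortion cannot be raised to $k^{1/2}$. Indeed, by John's theorem $E$ is $k^{1/2}$-isomorphic to a Hilbert space, and hence to a row of $C_p^k$.

For $D>1$, let $m_p(k,D)$ be the least $m$ such that every $k$-dimensional subspace of $C_p$ embeds in $C_p^m$ with distortion at most $D$. This number is finite, because the Banach--Mazur compactum is totally bounded. Taking $\ep=\ep_0$ in Theorem~\ref{main} gives the answer to the question of \cite{NPS}.

\begin{cor}\label{cor:m}
Let $1\le p<\infty$, $p\neq2$ and $D>1$. The function $k\mapsto m_p(k,D)$ eventually exceeds every computable function.
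\end{cor}

Passing to duals gives the next statement. For $p=\infty$ it says that the approximation of zonoids by zonotopes in \cite{BLM} has no effective counterpart for linear images of the unit ball of a matrix algebra.

\begin{cor}
Let $1<p\le\infty$, $p\ne2$, and let $(f,\ep)$ be admissible. For all large $k$, some $C_p^n$ has a $k$-dimensional quotient which is not $k^{\ep(k)}$-isomorphic to any quotient of $C_p^{f(k)}$.
\end{cor}

For $p<2$, the space $\Rad C_p$ of \cite{HRS} has an unconditional basis and does not embed locally in $L^p$. (Gao and Huang \cite{GH} have recently derived from it a subspace of a non-commutative $L^p$-space which has a symmetric basis and does not embed in $L^p$.) For $p>2$ this example is lost, since $\Rad C_p$ then embeds in $L^p$. Nevertheless we have the following.

\begin{thm}\label{unc}
For $2<p<\infty$, the space $E$ in Theorem~\ref{main} may be chosen with a $1$-unconditional basis.
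\end{thm}

In the introduction to \cite{RX}, Raynaud and Xu put forward, as a hypothesis, that for $p>2$ each subspace of a non-commutative $L^p$-space either embeds in a commutative $L^p$-space or contains $(\bigoplus_nC_p^n)_p$. This is false.

\begin{cor}
Let $2<p<\infty$. There is a subspace $X$ of $C_p$ which does not contain the spaces $C_p^n$ uniformly, and which does not embed in $L^p(\mu;C_p^m)$ for any $\mu$ and $m$.
\end{cor}

\begin{proof}
Let $X$ be the $\ell^p$-sum of the spaces given by Theorem~\ref{unc} for $f(k)=k$ and $\ep=\ep_0$. The second assertion is then clear. The first holds because $X$ has an unconditional basis and finite cotype, and by Pisier \cite{P} such a space cannot contain the $C_p^n$ uniformly.
\end{proof}

Non-linear maps do no better. Any $n$-point metric space embeds in a Hilbert space, and so in $C_p^n$, with bi-Lipschitz distortion $O(\log n)$, by \cite{B1}.

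\begin{thm}\label{metric}
Let $1\le p<\infty$, $p\ne2$, and let $(f,\ep)$ be admissible. For all large $n$ there is an $n$-point subset of $C_p$ all of whose embeddings in spaces $L^p(\mu;C_p^{f(n)})$ have bi-Lipschitz distortion greater than $(\log n)^{\ep(n)}$.
\end{thm}

In our last result, a finite-dimensional real normed space is presented by its unit ball, a polytope with rational vertices.

\begin{thm}\label{undec}
Let $p\ge1$ be rational, $p\neq2$, and let $D\ge2$ be an integer. No algorithm which halts on every input accepts all spaces that embed in $C_p$ with distortion at most $2$ and rejects all spaces that do not embed in $C_p$ with distortion at most $D$.
\end{thm}

The closest earlier work that we know is that of Regev and Vidick \cite{RV}. They found $n$ points of $C_1$ which require matrices of size exponential in $n$, provided the distortion is $1+O(n^{-c})$ for a certain constant $c$. The idea of forcing algebraic relations by norm identities, in the manner of the theory of non-local games, is theirs. The main theorem of \cite{NPS} concerns a different quantity, namely the linear dimension of a subspace of $C_1$ that receives $n$ given points. We know of no earlier super-polynomial lower bound on the matrix size at a fixed distortion.

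The paper is arranged as follows. Section~2 gives estimates, independent of the size of the matrices, for the case of near equality in Clarkson's inequality. In Section~3 we attach to each non-local game an inequality between sums of $p$-th powers of norms. A perfect strategy gives equality in it. On the other hand, it holds in $C_p^m$ with a constant less than one if the game has no good strategy of dimension $m$. Such constants multiply under tensor products, so a tiny gap becomes a large distortion. This tensor power device is standard; see \cite{BV} for its use in the complexity of $\ell^p$ operator norms. In Section~4 we combine these facts with the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of \cite{JNVWY}, which we use as a black box. Section~5 contains the proof of Theorem~\ref{unc}, and Section~6 those of Theorems~\ref{metric} and~\ref{undec}.

\section{Near equality in the Clarkson--McCarthy inequalities}

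All operators in this section are square matrices, and $\tr$ is the usual trace. Here and below, $C$ and $c$ are positive constants which may change from line to line. They depend only on the exponents involved, and never on the size of the matrices.

We use the following theorem of Ricard \cite{Ri}. {\it For $1\le s,t<\infty$, the Mazur map $u|x|\mapsto u|x|^{s/t}$ from $C_s$ to $C_t$ is H\"older continuous on bounded sets, with exponent $\min(1,s/t)$.} Since $x\mapsto|x|$ is Lipschitz on $C_2$ by \cite{AY}, it follows that
\begin{equation}\label{maz}
\big\||x|^{s/2}-|y|^{s/2}\big\|_2\le C\|x-y\|_s^{c}\qquad\text{if }\|x\|_s,\|y\|_s\le2 .
\end{equation}

\begin{DEF}
For $a,b\ge0$ and $r>0$, $r\ne1$, put
\[
\delta_r(a,b)=\sgn(r-1)\big[\tr(a+b)^r-\tr a^r-\tr b^r\big].
\]
For arbitrary $y,z$, for $p\ge1$ with $p\neq2$, and for $s\ge1$, put
\begin{align*}
\Delta_p(y,z)&=\sgn(p-2)\Big[\tfrac12\big(\|y+z\|_p^p+\|y-z\|_p^p\big)-\|y\|_p^p-\|z\|_p^p\Big],\\
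\om_s(y,z)&=\tr\big(|y|^{s/2}|z|^{s/2}\big)+\tr\big(|y^*|^{s/2}|z^*|^{s/2}\big).
\end{align*}
\end{DEF}

It is classical that $\delta_r$ and $\Delta_p$ are non-negative (cf.\ \cite{McC}); for the case of equality see the appendix to \cite{RX}. We need to know that they control the {\it overlap\/} $\om$.

\begin{lem}\label{mcc}
We have $\delta_r(a,b)\ge0$ and
\[
\big(\tr a^{r/2}b^{r/2}\big)^2\le C\,\delta_r(a,b)\,(\tr a^r+\tr b^r).
\]
\end{lem}

\begin{proof}
Write $a=\sum a_ie_i$ and $b=\sum b_je'_j$, where $(e_i)$ and $(e_j')$ are resolutions of the identity by rank one projections. The matrix $w_{ij}=\tr(e_ie'_j)$ is doubly stochastic. We claim that
\begin{equation}\label{claim}
\delta_r(a,b)\ge c\sum_{i,j}w_{ij}\min(a_i,b_j)^r .
\end{equation}
The lemma follows from this by the Cauchy--Schwarz inequality, because $\tr a^{r/2}b^{r/2}=\sum w_{ij}(a_ib_j)^{r/2}$ and $\sum w_{ij}\max(a_i,b_j)^r\le\tr a^r+\tr b^r$.

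Suppose first that $r<2$. For a suitable $\kappa>0$ and all $t\ge0$,
\begin{align*}
t^r&=\kappa\int_0^\infty\log(1+t/\lam)\,\lam^{r-1}d\lam&&\text{if }0<r<1,\\
t^r&=\kappa\int_0^\infty\big(t/\lam-\log(1+t/\lam)\big)\lam^{r-1}d\lam&&\text{if }1<r<2 .
\end{align*}
Put $A_\lam=a(\lam+a)^{-1}$ and $B_\lam=b(\lam+b)^{-1}$. Then
\[
1+(a+b)/\lam=(1+a/\lam)(1-A_\lam B_\lam)(1+b/\lam).
\]
Taking determinants, we obtain in both cases
\[
\delta_r(a,b)=\kappa\int_0^\infty-\log\det(1-A_\lam B_\lam)\,\lam^{r-1}d\lam .
\]
The eigenvalues of $A_\lam B_\lam$ lie in $[0,1)$. Hence
\[
-\log\det(1-A_\lam B_\lam)\ge\tr A_\lam B_\lam\ge\frac14\sum_{\min(a_i,b_j)\ge\lam}w_{ij},
\]
and integration gives \eqref{claim}.

Now let $r\ge2$. By Jensen's inequality for the convex function $t^{r-1}$,
\[
a_i\tr\big(e_i(a+b)^{r-1}\big)\ge a_i\Big(a_i+\sum_jw_{ij}b_j\Big)^{r-1}\ge a_i^r+\sum_jw_{ij}a_i^{r-1}b_j .
\]
Summing over $i$ gives $\tr(a(a+b)^{r-1})\ge\tr a^r+\sum w_{ij}a_i^{r-1}b_j$. Similarly $\tr(b(a+b)^{r-1})\ge\tr b^r$. Adding the two inequalities gives \eqref{claim}.
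\end{proof}

\begin{cor}\label{clark}
Let $1\le p<\infty$, $p\ne2$. Then $\Delta_p(y,z)\ge0$, and $\om_p(y,z)\le C\Delta_p(y,z)^{1/2}$ if $\|y\|_p,\|z\|_p\le1$.
\end{cor}

\begin{proof}
The mean of $|y+z|^2$ and $|y-z|^2$ is $|y|^2+|z|^2$. The function $h\mapsto\tr h^{p/2}$ on positive matrices is convex for $p>2$ and concave for $p<2$. So in both cases $\Delta_p(y,z)\ge\delta_{p/2}(|y|^2,|z|^2)$. The same holds for the adjoints, and Lemma~\ref{mcc} applies.
\end{proof}

\begin{lem}\label{add}
Let $1\le s<\infty$ and $\|y\|_s,\|z\|_s\le1$. Then
\[
\big\||y+z|^{s/2}-|y|^{s/2}-|z|^{s/2}\big\|_2\le C\,\om_s(y,z)^c .
\]
\end{lem}

\begin{proof}
Let $\hat x$ denote the image of $x$ under the Mazur map from $C_s$ to $C_2$, and let $\om=\om_s(y,z)$. Put $a=|y|^{s/2}$ and $b=|z|^{s/2}$. Let $h_+$ and $h_-$ be the positive and negative parts of $a-b$, and put $g=a-h_+=b-h_-$. Since $h_+h_-=0$,
\[
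\tr ab=\tr g^2+\tr gh_++\tr gh_-=\tr g^2+\tr bh_++\tr ah_-\ge\tr g^2 .
\]
Thus if $e$ is the support of $h_+$, then
\[
\|\hat y(1-e)\|_2=\|g(1-e)\|_2\le\om^{1/2},\qquad\|\hat ze\|_2=\|ge\|_2\le\om^{1/2}.
\]
The same argument for the adjoints gives a projection $e'$ for which $\|(1-e')\hat y\|_2$ and $\|e'\hat z\|_2$ are at most $\om^{1/2}$.

Define $y_0$ and $z_0$ by $\hat y_0=e'\hat ye$ and $\hat z_0=(1-e')\hat z(1-e)$. They lie in the unit ball of $C_s$. By Ricard's theorem, $\|y-y_0\|_s+\|z-z_0\|_s\le C\om^c$. The left supports of $y_0$ and $z_0$ are orthogonal, and so are the right supports. Therefore $|y_0+z_0|^{s/2}=|y_0|^{s/2}+|z_0|^{s/2}$, and three applications of \eqref{maz} finish the proof.
\end{proof}

\section{The norm inequality associated with a game}

We begin with the kind of inequality to be used.

\begin{DEF}
A $p$-test $\T=(V,\alpha,\beta)$ consists of a finite-dimensional real vector space $V$ and two finite families $(\alpha_i)$, $(\beta_j)$ in $V$. For a real-linear map $T$ from $V$ to a normed space $Y$, put
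\[
\alpha(T)=\Big(\sum_i\|T\alpha_i\|^p\Big)^{1/p},\qquad\beta(T)=\Big(\sum_j\|T\beta_j\|^p\Big)^{1/p}.
\]
Let $K(\T,Y)$ be the least $K$ such that $\alpha(T)\le K\beta(T)$ for all such $T$. The test $\T^{\otimes t}$ consists of $V^{\otimes t}$ and the families $(\alpha_{i_1}\otimes\dots\otimes\alpha_{i_t})$ and $(\beta_{j_1}\otimes\dots\otimes\beta_{j_t})$.
\end{DEF}

\begin{lem}\label{tensor}
If $E$ embeds real-linearly in $Y$, or in $L^p(\mu;Y)$, with distortion $D$, then
\[
K(\T^{\otimes t},E)\le D\,K(\T,Y)^t .
\]
\end{lem}

\begin{proof}
Let $K=K(\T,Y)$ and let $S:V^{\otimes t}\to Y$ be linear. For $0\le l\le t$ put
\[
\Sigma_l=\sum\big\|S(\beta_{j_1}\otimes\dots\otimes\beta_{j_l}\otimes\alpha_{i_{l+1}}\otimes\dots\otimes\alpha_{i_t})\big\|^p,
\]
where the sum is over all the indices. Fix every factor except the $l$-th, apply the definition of $K$ in that factor, and sum. This gives $\Sigma_{l-1}\le K^p\Sigma_l$, so $\Sigma_0\le K^{pt}\Sigma_t$. By integration the same inequality holds for maps into $L^p(\mu;Y)$. It passes to $E$ with the loss of a factor $D^p$.
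\end{proof}

\begin{DEF}
A game $G$ consists of a non-empty finite set $Q$, a set $A=\{1,\dots,\ell\}$ with $\ell\ge2$, and a set $L\subset U\times U$, where $U=Q\times A$. Its size is $N=|U|$.

A solution of $G$ is a family of projections $(P_u)_{u\in U}$ in some matrix algebra $M_n$ such that $\sum_aP_{q,a}=1$ for all $q\in Q$, and $P_uP_v=0$ for all $(u,v)\in L$.

A strategy of dimension $m$ consists of positive $m\times m$ matrices $\xi$ and $(F_u)_{u\in U}$ such that $\|\xi\|_2=1$ and $\sum_aF_{q,a}=1$ for all $q$. It is good if
\[
\sum_{(u,v)\in L}\tr(\xi F_u\xi F_v)<\frac12 .
\]
\end{DEF}

A good strategy of dimension $m$ can be padded to one of any larger dimension. The deep result that we need is the following.

\begin{thm}[Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}]\label{mip}
There is an algorithm which assigns to each Turing machine $\sM$ a game $G(\sM)$ such that:
\begin{itemize}
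\item[(a)] if $\sM$ halts on the empty input, then $G(\sM)$ has a solution;
\item[(b)] otherwise $G(\sM)$ has no good strategy of any dimension.
\end{itemize}
\end{thm}

\begin{rem}
Here is the translation from the language of \cite[Section~12]{JNVWY}. A two-player game is constructed there which has a projective, consistent and commuting (``PCC'') finite-dimensional strategy of value one if $\sM$ halts, and entangled value at most $1/2$ otherwise. Let $Q$ be the disjoint union of the question sets of the two players. Let $L$ consist of the rejected pairs of answers to those pairs of questions which have positive probability.

Consistency means that $(P\otimes1)\psi=(1\otimes P)\psi$, for the shared state $\psi$ and each projection $P$ of the strategy. So these projections commute with the reduced density of $\psi$, and their restrictions to its support form a solution. This gives (a). For (b), regard $\xi$ as a unit vector in $\ell^2_m\otimes\ell^2_m$, and let the players use the matrices $F_u$ and their transposes. The probability of the pair $(u,v)$, given the questions, is then $\tr(\xi F_u\xi F_v)$. So a good strategy wins with probability greater than $1/2$.
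\end{rem}

Fix a game $G$ of size $N$. Let $(x_u)$ be the unit vector basis of $\real^U$, and put $d_q=\sum_ax_{q,a}$. Let $\Pi$ be the following list of at most $2N^2$ pairs of vectors:
\[
\big(x_{q,a},\ x_{q,a+1}+\dots+x_{q,\ell}\big)\quad(q\in Q,\ a<\ell),\qquad(x_u,x_v)\quad((u,v)\in L).
\]
A solution defines a map $T_0x_u=P_u$. This map sends each $d_q$ to $1$, and each pair in $\Pi$ to a pair of orthogonal projections. The next lemma is an approximate converse. Its last step is an approximate form of the description of quantum correlations by Gram matrices of positive matrices; see \cite{SV}.

\begin{lem}\label{round}
Let $1\le s<\infty$. There is an integer $\nu_0$, depending only on $s$, with the following property. Suppose that $T:\real^U\to C_s^m$ is linear, that $\sum_u\|Tx_u\|_s=1$, and that
\[
\om_s(Ty,Tz)\le N^{-\nu_0}\ \text{ for }(y,z)\in\Pi,\qquad\|Td_q-Td_{q'}\|_s\le N^{-\nu_0}\ \text{ for }q,q'\in Q .
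\]
Then $G$ has a good strategy of dimension $m$.
\end{lem}

\begin{proof}
Write $\delta=N^{-\nu_0}$. Since $N\ge2$, any given expression $CN^C\delta^c$ can be made as small as we wish, for all $N$ at once, by the choice of $\nu_0$. Fix $q_0\in Q$ and put
\[
\xi_u=|Tx_u|^{s/2},\qquad\zeta_q=\sum_a\xi_{q,a},\qquad\xi=|Td_{q_0}|^{s/2}.
\]
By hypothesis $\tr\xi_u\xi_v\le\delta$ for $(u,v)\in L$. The images under $T$ of $d_q$, and of all the vectors occurring in $\Pi$, lie in the unit ball. Apply Lemma~\ref{add} in turn to the $\ell-1$ pairs of the first kind which belong to $q$, and then apply \eqref{maz} to $Td_q$ and $Td_{q_0}$. This yields, with $c\le1$,
\begin{equation}\label{zeta}
\|\zeta_q-\xi\|_2\le\eta:=CN\delta^c\qquad\text{for all }q .
\end{equation}
Some $u=(q,a)$ has $\|Tx_u\|_s\ge1/N$, and $0\le\xi_u\le\zeta_q$. So we may assume that
\[
\tfrac12N^{-s/2}\le\|\xi\|_2\le1\qquad\text{and}\qquad\|\zeta_q\|_2\le2\ \text{ for all }q .
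\]

Define $F_{q,a}=\zeta_q^{-1/2}\xi_{q,a}\zeta_q^{-1/2}$ on the support of $\zeta_q$, and add the projection onto the kernel of $\zeta_q$ to $F_{q,1}$. Then $F_{q,a}\ge0$, $\sum_aF_{q,a}=1$, and $\zeta_q^{1/2}F_{q,a}\zeta_q^{1/2}=\xi_{q,a}$. By \eqref{zeta} and Ricard's theorem, $\|\zeta_q^{1/2}-\xi^{1/2}\|_4\le C\eta^{1/2}$. H\"older's inequality now gives
\[
\big\|\xi^{1/2}F_u\xi^{1/2}-\xi_u\big\|_2\le C\eta^{1/2}\qquad\text{for all }u .
\]
Hence, for $(u,v)\in L$,
\[
\tr(\xi F_u\xi F_v)=\tr\big(\xi^{1/2}F_u\xi^{1/2}\cdot\xi^{1/2}F_v\xi^{1/2}\big)\le\tr\xi_u\xi_v+C\eta^{1/2}\le C\eta^{1/2}.
\]
Replace $\xi$ by $\xi/\|\xi\|_2$ and sum over $L$. The result is at most $CN^{s+2}\eta^{1/2}$, which is less than $1/2$ if $\nu_0$ is large.
\end{proof}

Now let $1\le p<\infty$, $p\ne2$. We define a $p$-test $\T_G$. Its space $V$ is the quotient of $\real^U$ by the span of the vectors $d_q-d_{q'}$. Form two families in $V$. The first lists $y$ and $z$, and the second lists $2^{-1/p}(y+z)$ and $2^{-1/p}(y-z)$, for each $(y,z)\in\Pi$. If $p<2$, let $\beta$ be the first family and $\alpha$ the second. If $p>2$, exchange their roles. Either family spans $V$, and for every linear $T:V\to C_p^m$,
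\begin{equation}\label{defect}
\beta(T)^p-\alpha(T)^p=\sum_{(y,z)\in\Pi}\Delta_p(Ty,Tz).
\end{equation}

\begin{prop}\label{test}
There is an integer $\nu$, depending only on $p$, such that the following hold for each game $G$ of size $N$.
\begin{itemize}
\item[(a)] If $G$ has a solution, then for each $t$ there is a real subspace $E_0$ of some $C_p^n$ with $\dim E_0\le N^t$ and $K(\T_G^{\otimes t},E_0)\ge1$.
\item[(b)] If $G$ has no good strategy of dimension $m$, then $K(\T_G,C_p^m)\le1-N^{-\nu}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The map $T_0$ given by a solution is well defined and non-zero on $V$. All the terms on the right of \eqref{defect} vanish for it, so $\alpha(T_0)=\beta(T_0)>0$. Let $E_0$ be the range of $S=T_0^{\otimes t}$. The Schatten norm is multiplicative on tensor products of matrices. Hence the two sides of the test $\T_G^{\otimes t}$, evaluated at $S$, are $\alpha(T_0)^t$ and $\beta(T_0)^t$. These are equal and positive.

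(b) Let $T:V\to C_p^m$ be non-zero, and normalize it so that $\sum_u\|Tx_u\|_p=1$. Then $\beta(T)^p\le CN^2$. The second condition of Lemma~\ref{round}, with $s=p$, holds by the definition of $V$. So the first condition must fail for some pair in $\Pi$. By Corollary~\ref{clark}, that pair contributes at least $cN^{-2\nu_0}$ to \eqref{defect}, and the other pairs contribute non-negative amounts. Therefore
\[
\alpha(T)^p\le\big(1-cN^{-2\nu_0-2}\big)\beta(T)^p .
\]
Since $N\ge2$, this gives (b) for a suitable $\nu$.
\end{proof}

\section{Proof of the Main Theorem}

We need, for each large $k$, a game which is very small compared with $k$, and which has a solution but no good strategy of dimension $f(k)$. It comes from a machine which examines its own game. Self-reference of this kind is also used in \cite{JNVWY}.

\begin{lem}\label{choice}
Let $(f,\ep)$ be admissible and let $\nu\in\nat$. For every sufficiently large $k$ there are a game $G$, of size $N$ say, and an integer $t\ge1$ such that:
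\begin{itemize}
\item[(i)] $G$ has a solution;
\item[(ii)] $G$ has no good strategy of dimension $f(k)$;
\item[(iii)] $N^t\le k$ and $(1-N^{-\nu})^{-t}>k^{\ep(k)}$.
\end{itemize}
\end{lem}

\begin{proof}
For a game $G$ of size $N$, let $\kappa(G)$ be the least $k\ge N$ with $\ep(k)<N^{-\nu-2}$. This number is computable from $G$. If $k\ge\kappa(G)$, let $t\ge1$ be the largest integer with $N^t\le k$. Then $k<N^{2t}$, and so
\[
(1-N^{-\nu})^{-t}\ge\exp(tN^{-\nu})\ge k^{N^{-\nu}/(2\log N)}\ge k^{N^{-\nu-2}}>k^{\ep(k)} .
\]
Thus (iii) can be met whenever $k\ge\kappa(G)$.

Next, the existence of a good strategy of a given dimension for a given game is a first order statement about real numbers, with rational coefficients. So it is decidable, by Tarski's theorem.

By Kleene's recursion theorem (see \cite[Chapter~11]{Ro}), a program with input $j$ may make use of its own description. Let $\sM_j$ be such a program with the input $j$ built in, so that $\sM_j$ has access to the descriptions of all the machines $\sM_i$. Write
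\[
G_j=G(\sM_j),\qquad k_j=\max\{j,\kappa(G_j)\},\qquad m_j=\max\{f(k):k\le k_{j+1}\}.
\]
We choose the program so that $\sM_j$ acts as follows. It computes $G_j$ and $m_j$, and decides whether $G_j$ has a good strategy of dimension $m_j$. It halts if there is none, and runs forever otherwise. The preliminary computations always terminate, since the algorithm of Theorem~\ref{mip} terminates on every description of a machine.

If $\sM_j$ did not halt, then $G_j$ would have a good strategy, contrary to Theorem~\ref{mip}(b). So $\sM_j$ halts. Consequently $G_j$ has no good strategy of dimension $m_j$, while by Theorem~\ref{mip}(a) it has a solution.

Finally let $k\ge k_1$. Since $k_j\ge j$, there is a largest $j$ with $k_j\le k$. Then $\kappa(G_j)\le k<k_{j+1}$, so $f(k)\le m_j$, and $G=G_j$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\nu$ be as in Proposition~\ref{test}. For large $k$, choose $G$ and $t$ by Lemma~\ref{choice}, and let $E_0$ be as in Proposition~\ref{test}(a). Since $\dim E_0\le N^t\le k$, the space $E_0$ lies in a $k$-dimensional complex subspace $E$ of some $C_p^n$. Suppose that $E$ embeds in $L^p(\mu;C_p^{f(k)})$ with distortion $D$. By Lemma~\ref{tensor} and Proposition~\ref{test}(b),
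\[
1\le K(\T_G^{\otimes t},E)\le D\,K\big(\T_G,C_p^{f(k)}\big)^t\le D(1-N^{-\nu})^t .
\]
Hence $d_p(E,f(k))\ge(1-N^{-\nu})^{-t}>k^{\ep(k)}$.
\end{proof}

\begin{rem}
The exponent $p$ enters the machines $\sM_j$ only through the integer $\nu$. So $p$ need not be a computable number.
\end{rem}

\section{An improvement of the Main Theorem for $p>2$}

Let $2<p<\infty$ and $r=p/2$. The norm on the span of an unconditional sequence in $C_p$ is governed by sums of positive operators in $C_r$. So we look for a test which involves only positive combinations of the $x_u$. The relations $d_q=d_{q'}$ can no longer be imposed. We enforce them by uniform convexity instead.

For a game $G$ we define an $r$-test $\T_G^+$ on $\real^U$. For each $(y,z)\in\Pi$, put $y$ and $z$ in $\alpha$, and put $y+z$ in $\beta$. For each $q,q'\in Q$, put $\frac12(d_q+d_{q'})$ in $\alpha$, and put $2^{-1/r}d_q$ and $2^{-1/r}d_{q'}$ in $\beta$. All these vectors have non-negative coordinates. Call a linear map into matrices, or matrix-valued functions, {\it positive\/} if it sends the basis vectors to positive elements.

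\begin{lem}\label{cone}
There is an integer $\nu$, depending only on $p$, such that the following hold for each game $G$ of size $N$, with $\alpha$ and $\beta$ taken from $\T_G^+$.
\begin{itemize}
\item[(a)] If $T_0$ is given by a solution of $G$, then $\alpha(T_0)=\beta(T_0)>0$.
\item[(b)] If $G$ has no good strategy of dimension $m$, then $\alpha(T)\le(1-N^{-\nu})\beta(T)$ for every positive $T:\real^U\to C_r^m$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\theta(a,b)=\frac12(\|a\|_r^r+\|b\|_r^r)-\|\frac12(a+b)\|_r^r$. For positive $T$ we have
\begin{equation}\label{defect2}
\beta(T)^r-\alpha(T)^r=\sum_{(y,z)\in\Pi}\delta_r(Ty,Tz)+\sum_{q,q'}\theta(Td_q,Td_{q'}).
\end{equation}
All the terms are non-negative, and they vanish for $T_0$. This proves (a).

For (b), we may assume that $\sum_u\|Tx_u\|_r=1$, so that $\beta(T)^r\le CN^2$. Let $a$ and $b$ be positive matrices in the unit ball of $C_r$. Lemma~\ref{mcc} gives $\om_r(a,b)\le C\delta_r(a,b)^{1/2}$. Since $r>1$, the Clarkson--McCarthy inequalities \cite{McC} give
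\[
\|a-b\|_r^{\max(r,r')}\le C\,\theta(a,b),\qquad 1/r+1/r'=1 .
\]
One of the conditions of Lemma~\ref{round}, with $s=r$, must fail. So the sum \eqref{defect2} is at least $cN^{-C}$, and (b) follows as in Proposition~\ref{test}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unc}]
Apply Lemma~\ref{choice} to the admissible pair $(2f,\,2\ep+\ep_0)$ and the integer $\nu$ of Lemma~\ref{cone}. For large $k$ this gives $G$ and $t$. Let $(P_u)$ be a solution of $G$, and let $S=T_0^{\otimes t}$. For $\bu=(u_1,\dots,u_t)\in U^t$ put
\[
P_\bu=P_{u_1}\otimes\dots\otimes P_{u_t},\qquad b_\bu=e_{\bu,1}\otimes P_\bu ,
\]
where the $e_{\bu,1}$ are distinct matrix units in one column. For all scalars $(a_\bu)$,
\begin{equation}\label{lattice}
\Big\|\sum a_\bu b_\bu\Big\|_p^p=\Big\|\sum|a_\bu|^2P_\bu\Big\|_r^r .
\end{equation}
So the non-zero $b_\bu$ form a $1$-unconditional basis of their span, whose dimension is at most $N^t\le k$. Let $E$ be the $\ell^p$-sum of this span and a space $\ell^p_j$, with $j$ chosen so that $\dim E=k$.

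Let $m=f(k)$, and let $J:E\to L^p(\mu;C_p^m)$ be real-linear with $\|x\|\le\|Jx\|\le D\|x\|$. Put $y_\bu=Jb_\bu$. Define a positive map $H:\real^{U^t}\to L^r(\mu;C_r^{2m})$ by
\[
H\gamma=\sum_\bu\gamma_\bu\,\big(y_\bu^*y_\bu\oplus y_\bu y_\bu^*\big).
\]
For $\gamma\ge0$, the non-commutative Khintchine inequality \cite{LP}, integrated with respect to $\mu$, states that
\[
\tfrac12\|H\gamma\|^r\le\EE\Big\|\sum\pm\gamma_\bu^{1/2}y_\bu\Big\|^p\le C\|H\gamma\|^r ,
\]
where $\EE$ is the average over all choices of signs. By \eqref{lattice}, the middle term lies between $\|S\gamma\|^r$ and $D^p\|S\gamma\|^r$. Thus
\begin{equation}\label{compare}
\|S\gamma\|^r\le C\|H\gamma\|^r\le2CD^p\|S\gamma\|^r\qquad\text{for all }\gamma\ge0 .
\end{equation}

Now let $\alpha_t$ and $\beta_t$ denote the two sides of the test $(\T_G^+)^{\otimes t}$. Fixing all but one of the factors of a positive map at non-negative vectors gives a positive map. So the proof of Lemma~\ref{tensor} applies to positive maps. Since $G$ has no good strategy of dimension $2m$, Lemma~\ref{cone}(b) yields
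\[
\alpha_t(H)\le(1-N^{-\nu})^t\beta_t(H).
\]
On the other hand, $\alpha_t(S)=\beta_t(S)>0$ by Lemma~\ref{cone}(a). With \eqref{compare}, this gives $1\le2CD^p(1-N^{-\nu})^{rt}$. Hence
\[
d_p(E,f(k))\ge c\,(1-N^{-\nu})^{-t/2}\ge c\,k^{\ep(k)+\ep_0(k)/2},
\]
and the last expression exceeds $k^{\ep(k)}$ for large $k$.
\end{proof}

\section{Complements on finite subsets and on decidability}

To pass from subspaces to finite sets we use a form of Bourgain's discretization theorem \cite{B2}, due to Giladi, Naor and Schechtman \cite{GNS}. Crude bounds suffice for us, and we include a proof of the version we need.

\begin{lem}\label{disc}
Let $E$ be a real normed space of dimension $k$, and let $D\ge1$. There is a set $\Gamma\subset E$ with at most $(10^3k^4D^2)^k$ points and the following property. If $\Gamma$ embeds in a Banach space $Y$ with bi-Lipschitz distortion at most $D$, then $E$ embeds linearly in $L^p([0,1]^k;Y)$ with distortion at most $12D$.
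\end{lem}

\begin{proof}
Using an Auerbach basis, identify $E$ with $\real^k$ so that $\|x\|_\infty\le\|x\|\le\|x\|_1$. Put
\[
R_1=4k^2,\qquad R_2=10kDR_1,\qquad R_3=6kDR_2=240k^4D^2,
\]
and let $\Gamma=\zed^k\cap[-2R_3,2R_3]^k$. Suppose that $\phi:\Gamma\to Y$ satisfies $\|u-v\|\le\|\phi(u)-\phi(v)\|\le D\|u-v\|$. Extend $\phi$ by rounding each coordinate down to an integer. All the points used below lie in the domain of this extension, and there
\begin{equation}\label{coarse}
\|z-z'\|-k\le\|\phi(z)-\phi(z')\|\le D\big(\|z-z'\|+k\big).
\end{equation}
Let $\rho$ be the product of $k$ triangular probability densities on $[-R_1,R_1]$, and let $g=\phi*\rho$. Then $g$ is continuously differentiable, and $\|g(z)-\phi(z)\|\le2kDR_1$. Fix $x$ with $\|x\|=1$. We have $g'(z)x=(\phi*\partial_x\rho)(z)$ and $\|\partial_x\rho\|_{L^1}\le2k/R_1$.

For $0\le s\le k$, \eqref{coarse} gives
\[
\|g'(z+sx)x-g'(z)x\|\le2kD\cdot2k/R_1=D .
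\]
Also $\|g(z+kx)-g(z)\|\le2kD$. Writing this last difference as the integral of $g'(z+sx)x$, we obtain $\|g'(z)x\|\le3D$.

In the other direction, $\|g(z+R_2x)-g(z)\|\ge R_2-k-4kDR_1\ge R_2/2$. So the average of $\|g'(z+sx)x\|$ over $0\le s\le R_2$ is at least $1/2$. Now average over $z$ in the cube $B=[-R_3,R_3]^k$. Translating $B$ by $sx$ changes the average of $\|g'(z)x\|$ by at most $3D\cdot kR_2/(2R_3)=1/4$. Hence the average of $\|g'(z)x\|$ over $B$ is at least $1/4$. The map $x\mapsto g'(\cdot)x$, with normalized Lebesgue measure on $B$, is the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{metric}]
Put $f_1(k)=\max\{f(n):n<2^{(k+1)^2}\}$ and $\ep_1=4\ep+\ep_0$. The pair $(f_1,\ep_1)$ is admissible. Given a large $n$, let $k=\lfloor\sqrt{\log_2n}\rfloor$ and $D=(\log n)^{\ep(n)}$. Then $f(n)\le f_1(k)$ and $D\le k^{4\ep(k)}\le k$, and also $12D\le k^{\ep_1(k)}$.

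Let $E$ be the space given by Theorem~\ref{main} for $(f_1,\ep_1)$ and $k$. Its real dimension is $2k$. For large $n$, the set $\Gamma\subset E$ of Lemma~\ref{disc} has at most $2^{k^2}\le n$ points; enlarge it to $n$ points. If this set embedded in $L^p(\mu;C_p^{f(n)})$ with distortion at most $D$, the lemma would give $d_p(E,f_1(k))\le12D\le k^{\ep_1(k)}$. This contradicts the choice of $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{undec}]
Suppose that there were such an algorithm. We show how to decide whether a given machine $\sM$ halts. Compute $G=G(\sM)$, its size $N$, and an integer $t$ with $D(1-N^{-\nu})^t<1/4$, where $\nu$ is as in Proposition~\ref{test}. Next compute a finite list of spaces with rational polytopes as unit balls, such that each non-zero real normed space of dimension at most $N^t$ is within Banach--Mazur distance $2$ of a space on the list. (In each dimension, it suffices to take all the symmetric polytopes with interior whose vertices lie in a fine enough grid in the unit cube.)

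Run the algorithm on each space $F$ of the list. For each accepted $F$, compute $K(\T_G^{\otimes t},F)$ with error less than $1/10$. This is possible because $p$ is rational and the $\beta$-family spans $V^{\otimes t}$. Indeed, the constant is then the maximum of an explicit continuous function on the unit sphere of a finite-dimensional space of linear maps.

If $\sM$ halts, some $F$ on the list is within distance $2$ of the space $E_0$ of Proposition~\ref{test}(a). This $F$ is accepted, and $K(\T_G^{\otimes t},F)\ge1/2$. If $\sM$ does not halt, Proposition~\ref{test}(b) applies to every $m$. By density, $K(\T_G,C_p)\le1-N^{-\nu}$. Every accepted $F$ embeds in $C_p$ with distortion at most $D$, so $K(\T_G^{\otimes t},F)<1/4$ by Lemma~\ref{tensor}. The two cases are thus distinguished, and this is impossible.
\end{proof}

Our argument leaves two questions open. The exponent that it produces is about $N^{-\nu}/\log N$, and the size $N$ of the game must grow with $k$. So it does not reach a fixed power of $k$. Also, Section~5 uses the form that the Khintchine inequality takes for $p>2$.

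\begin{Problem}
Does Theorem~\ref{main} hold with a positive constant, depending only on $p$, in place of $\ep(k)$? Does Theorem~\ref{unc} hold for $1\le p<2$?
\end{Problem}

\begin{thebibliography}{JNVWY}
\bibitem[AY]{AY} H.~Araki and S.~Yamagami, {\it An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. {\bf 81} (1981), 89--96.
\bibitem[BV]{BV} A.~Bhaskara and A.~Vijayaraghavan, {\it Approximating matrix $p$-norms}, Proc. 22nd ACM--SIAM Symposium on Discrete Algorithms (2011), 497--511.
\bibitem[B1]{B1} J.~Bourgain, {\it On Lipschitz embedding of finite metric spaces in Hilbert space}, Israel J. Math. {\bf 52} (1985), 46--52.
\bibitem[B2]{B2} J.~Bourgain, {\it Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms}, Lecture Notes in Math. {\bf 1267}, Springer, 1987, 157--167.
\bibitem[BLM]{BLM} J.~Bourgain, J.~Lindenstrauss and V.~Milman, {\it Approximation of zonoids by zonotopes}, Acta Math. {\bf 162} (1989), 73--141.
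\bibitem[GH]{GH} C.~Gao and J.~Huang, {\it Non-equivalence of $L_p$-embeddings of symmetric operator ideals and their commutative cores}, arXiv:2611.40414.
\bibitem[GNS]{GNS} O.~Giladi, A.~Naor and G.~Schechtman, {\it Bourgain's discretization theorem}, Ann. Fac. Sci. Toulouse Math. {\bf 21} (2012), 817--837.
\bibitem[HRS]{HRS} U.~Haagerup, H.P.~Rosenthal and F.A.~Sukochev, {\it Banach embedding properties of non-commutative $L^p$-spaces}, Mem. Amer. Math. Soc. {\bf 163} (2003), no.~776; arXiv:math/0005150.
\bibitem[JNVWY]{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright and H.~Yuen, {\it $\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383; see also Comm. ACM {\bf 64} (2021), no.~11, 131--138.
\bibitem[LP]{LP} F.~Lust-Piquard, {\it In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris {\bf 303} (1986), 289--292.
\bibitem[McC]{McC} C.A.~McCarthy, {\it $c_p$}, Israel J. Math. {\bf 5} (1967), 249--271.
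\bibitem[NPS]{NPS} A.~Naor, G.~Pisier and G.~Schechtman, {\it Impossibility of dimension reduction in the nuclear norm}, Discrete Comput. Geom. {\bf 63} (2020), 319--345.
\bibitem[P]{P} G.~Pisier, {\it Some results on Banach spaces without local unconditional structure}, Compositio Math. {\bf 37} (1978), 3--19.
\bibitem[RX]{RX} Y.~Raynaud and Q.~Xu, {\it On subspaces of non-commutative $L_p$-spaces}, J. Funct. Anal. {\bf 203} (2003), 149--196.
\bibitem[RV]{RV} O.~Regev and T.~Vidick, {\it Bounds on dimension reduction in the nuclear norm}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. {\bf 2266}, Springer, 2020.
\bibitem[Ri]{Ri} \'E.~Ricard, {\it H\"older estimates for the noncommutative Mazur maps}, Arch. Math. (Basel) {\bf 104} (2015), 37--45.
\bibitem[Ro]{Ro} H.~Rogers, {\it Theory of Recursive Functions and Effective Computability}, McGraw-Hill, 1967.
\bibitem[Sch]{Sch} G.~Schechtman, {\it More on embedding subspaces of $L_p$ in $\ell_r^n$}, Compositio Math. {\bf 61} (1987), 159--169.
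\bibitem[SV]{SV} J.~Sikora and A.~Varvitsiotis, {\it Linear conic formulations for two-party correlations and values of nonlocal games}, Math. Program. {\bf 162} (2017), 431--463.
\bibitem[T]{T} M.~Talagrand, {\it Embedding subspaces of $L_1$ into $\ell_1^N$}, Proc. Amer. Math. Soc. {\bf 108} (1990), 363--369.
\end{thebibliography}
\end{document}
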